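# Smooth hyperbolic attractors mix exponentially unless they are jointly integrable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperbolic attractor of a $C^\infty$ flow, in any dimension, is exponentially mixing if and only if its strong stable and unstable laminations are not jointly integrable. This includes all transitive Anosov flows and holds for every Hölder equilibrium state. No bunching, contact structure or regularity of the foliations is assumed. We deduce a prime orbit theorem with exponential error term, and we remove the bunching hypothesis from Leclerc's Fourier decay theorem for $C^\infty$ maps.

## 1. Introduction

Let $\phi^t$ be a $C^\infty$ flow and $\Lambda$ a *hyperbolic attractor*: an attracting basic set that is neither a fixed point nor a closed orbit. The case where $\Lambda$ is the whole manifold is that of a transitive Anosov flow.

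Follow strong stable and strong unstable leaves alternately around a small quadrilateral with corners in $\Lambda$. One returns to the initial orbit with a time shift, the *temporal distance*. We call $\Lambda$ *jointly integrable* if this shift vanishes for all sufficiently small quadrilaterals. For Anosov flows this means that $E^s\oplus E^u$ is integrable.

An invariant measure $\mu$ is *exponentially mixing* if for every $\alpha>0$ there are $C,c>0$ such that
$$\Big|\int F\cdot G\circ\phi^t\,d\mu-\int F\,d\mu\int G\,d\mu\Big|\le Ce^{-ct}\|F\|_{C^\alpha}\|G\|_{C^\alpha}\qquad(t\ge0).$$
The Bowen–Ruelle conjecture asserts that a topologically mixing Anosov flow is exponentially mixing for all equilibrium states of Hölder potentials.

**Previous results.**

- Dolgopyat [Do] proved exponential mixing of the SRB measure for Anosov flows with $C^1$, jointly non-integrable foliations. Without the $C^1$ assumption he obtained superpolynomial mixing.
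- For contact Anosov flows, Liverani [Li] treated the volume and Stoyanov [St] treated general equilibrium states.
- Araújo–Butterley–Varandas [ABV] and Butterley–War [BW] treated SRB measures when the stable foliation is at least $C^1$. The preprint [Ar] announces the SRB case when $\dim E^u=1$.
- Tsujii and Zhang [TZ] proved the conjecture for $C^\infty$ flows in dimension three.

The general higher-dimensional problem is recorded as open in the 2026 survey [DL]. The same obstacle, the lack of Dolgopyat estimates for merely Hölder foliations, is the reason for the bunching hypothesis in [L1]. On surfaces, [L2] overcomes it for area-preserving maps.

**Theorem A.** *For a hyperbolic attractor $\Lambda$ of a $C^\infty$ flow, the following are equivalent.*

1. *$\Lambda$ is not jointly integrable.*
2. *Every equilibrium state of a Hölder potential on $\Lambda$ is exponentially mixing.*
3. *Some such equilibrium state is exponentially mixing.*

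*In this case the number of closed orbits in $\Lambda$ of least period at most $T$ is $\operatorname{li}(e^{hT})+O(e^{(h-c)T})$, where $h$ is the topological entropy and $c>0$.*

**Corollary B.** *A topologically mixing $C^\infty$ Anosov flow satisfies the Bowen–Ruelle conjecture, except possibly when it has a connected global section $N$ whose return map fixes a nonzero class in $H^1(N;\mathbb R)$. The conjecture holds for all $C^\infty$ Anosov flows of codimension one.*

No Anosov diffeomorphism fixing such a class is known, and none exists on an infranilmanifold.

**Corollary C.** *Let $\Lambda$ be an attractor of a $C^\infty$ Axiom A diffeomorphism of a closed manifold, with $\dim E^u=1$. Suppose that the unstable Lyapunov exponents of its periodic orbits span an infinite-dimensional $\mathbb Q$-vector space. Let $\mu$ be a Hölder equilibrium state, $\chi$ a Hölder function, and $\Phi$ a $C^{1+\alpha}$ function with $\partial_u\Phi\neq0$ on $\operatorname{supp}\chi$. Then $\int e^{i\xi\Phi}\chi\,d\mu=O(|\xi|^{-c})$ for some $c>0$.*

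This is [L1, Theorem 1.2] without its bunching condition.

We do not treat finite smoothness. We also do not prove Plante's conjecture that a jointly integrable Anosov flow is never mixing. By Theorem A, that qualitative statement is now equivalent to the Bowen–Ruelle conjecture in the $C^\infty$ category.

**Method.** To each word $w$ of the symbolic coding we attach the largest temporal distance $\Omega(w)$ of a quadrilateral with itinerary $w$. We show that, at most times, extending $w$ decreases $\Omega(w)$ at least exponentially (§4) and at most exponentially (§5). The rate in the second bound does not depend on the proportion of exceptional times. This yields many words at every prescribed scale (§6), and each of them produces cancellation (§7).

Finite-dimensional approximation of the temporal distance and the use of adapted scales are ideas from [TZ]. Section 4 uses anisotropic Sobolev spaces in the manner of [BT, FRS]. Section 7 is Dolgopyat's scheme, in an $L^2$ form close to [DJ].

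## 2. Smooth models

Let $\Sigma$ be a mixing subshift of finite type with shift $\sigma$. An admissible word $w=w_0\dots w_n$ has length $|w|=n$. A *past* is a sequence $x=(\dots,x_{-1},x_0)$ and a *future* is a sequence $y=(y_0,y_1,\dots)$. All concatenations overlap in one letter. We write $[w]$ for the set of futures beginning with $w$, and $\operatorname{osc}_wh$ for the oscillation of $h$ on $[w]$. For $\omega\in\Sigma$, put $\omega[p,q]=\omega_p\dots\omega_q$.

A *smooth model* assigns two objects to each word $e$ of length one:

- a $C^\infty$ diffeomorphism $f_e$ of $\mathbb R^{d}=\mathbb R^{d_s}\times\mathbb R^{d_u}$, with coordinates $(s,u)$;
- a function $t_e\in C_c^\infty(\mathbb R^d)$.

We require that $f_e$ be sufficiently $C^1$-close to a linear map $\operatorname{diag}(A_s,A_u)$ with $\|A_s\|,\|A_u^{-1}\|\le\lambda<1$, and equal to it outside a compact set. For a word $w$, let $f_w$ be the composition along $w$ and $t_w$ the corresponding sum of times.

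Let $B$ be the closed unit ball of $\mathbb R^{d_u}$. The stable manifold theorem gives graphs $\Gamma_x=\{s=\gamma_x(u)\}$ and $\Gamma^y=\{u=\gamma^y(s)\}$, with sup norms and Lipschitz constants at most $1/10$, such that $f_w\Gamma_x=\Gamma_{xw}$ and $f_w\Gamma^{wy}=\Gamma^y$. Summing differences of the $t_e$ along backward and forward orbits gives functions $T_x(u)$ on $\Gamma_x$ and $T^y(s)$ on $\Gamma^y$. They vanish at $0$ and satisfy
$$T_{xw}\circ f_w=T_x+t_w+\text{const},\qquad T^{wy}=t_w+T^y\circ f_w+\text{const}.\tag{1}$$

The following standard facts hold for every $\theta<1$ close enough to $1$.

- The functions $\gamma_x,T_x$ are bounded in every $C^k$ on compact sets. They change by at most $C_k\theta^n$ in $C^k$ if $x$ is replaced by a past ending with the same word of length $n$. The same holds for futures. By interpolation, $\theta$ does not depend on $k$.
- In the coordinate $u$, the map $f_w^{-1}:\Gamma_{xw}\to\Gamma_x$ restricts to a $\theta^{|w|}$-Lipschitz map $g_{x,w}:B\to B$. Its derivatives of orders $1,\dots,k$ are at most $C_k\theta^{|w|}$. For $|w|=1$, its inverse is bounded in every $C^k$.

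For $x_0=y_0$, let $(s(x,y),u(x,y))$ be the point $\Gamma_x\cap\Gamma^y$. Define
$$H(x,y)=T_x(u(x,y))+T^y(s(x,y)),$$
$$\Delta(x,x';y,y')=H(x,y)-H(x',y)-H(x,y')+H(x',y'),$$
$$\Omega(w)=\max\{|\Delta(x,x';y,y')|:\ y,y'\in[w],\ x_0=x_0'=w_0\}.$$
By (1), $\Delta(x,x';wy,wy')=\Delta(xw,x'w;y,y')$. Hence
$$\Omega(vwv')\le\Omega(w)\le C\theta^{|w|}.$$

The roof function $\hat\tau(xy)$ is the value of $t_{y_0y_1}$ at $\Gamma_x\cap\Gamma^y$. Fix a past $x^a$ ending in each letter $a$, and put $k(xy)=H(x^{y_0},y)-T^y(s(x,y))$. By (1), the function $\tau=\hat\tau+k-k\circ\sigma$ depends only on the future, and
$$\tau(ey)=H(x^{e_0}e,y)-H(x^{y_0},y)+\text{const}(e).$$
Its Birkhoff sums therefore satisfy
$$\tau_m(vy)-\tau_m(vy')=\Delta(x^{v_0}v,x^{y_0};y,y')\qquad(|v|=m).\tag{2}$$

**Coding a flow.** Every nontrivial basic set of a $C^\infty$ flow has a smooth model. Take a Markov family in smooth transversals, with mixing subshift [Bo, BR], and an adapted metric for the Poincaré maps. Recode by long central blocks. In each new rectangle, centre an affine chart with axes along the stable and unstable spaces, and rescale it. If the charts are small and the blocks are then taken long enough, the Poincaré maps are as close to block-diagonal linear maps as we wish. Extend them by cutoffs. In this model, $\Delta$ is the temporal distance up to sign.

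Call a model

- *non-flat* if $\max_{|w|=n}\Omega(w)\ge e^{-A_0n}$ for some $A_0$ and all large $n$;
- *nondegenerate* if, for every past $x$, any smooth function vanishing on $Y_x=\{u(x,y):y_0=x_0\}$ vanishes to infinite order on $Y_x$.

Applying $g_{x,v}$ shows that nondegeneracy passes to each piece $\{u(x,y):y\in[v]\}$.

Let $\psi$ be a real Hölder function of the future, and set
$$\mathcal L_zh(y)=\sum_{\sigma y'=y}e^{\psi(y')+z\tau(y')}h(y').$$
Assume $\mathcal L_01=1$, and let $\mu$ be the Gibbs measure. Let $y\wedge y'$ denote the longest common prefix. We use the Lipschitz norm for the metric $\theta^{|y\wedge y'|}$, with $\theta$ so close to $1$ that $\psi$ is Lipschitz.

**Theorem 1.** *For a non-flat, nondegenerate smooth model there are $C,c>0$ such that*
$$\|\mathcal L_z^j\|_{\rm Lip}\le C|z|^2e^{-cj}\qquad(j\ge0,\ |\operatorname{Re}z|\le c,\ |\operatorname{Im}z|\ge C).$$

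Sections 3–7 prove this theorem. We use the following consequence of the Gibbs property and Azuma's inequality.

**(G)** Reveal the letters of $\omega$ from left to right. At stopping times at least $l$ apart, prescribe an admissible continuation of length $l$. Each prescription is followed with conditional probability at least $c_l>0$. The probability that $j$ prescriptions are made and fewer than $c_lj/2$ of them are followed is exponentially small in $j$.

## 3. Finite-dimensional approximation

In §§3–6, $r$ and $L\ge3$ are fixed integers, $n$ is large, and
$$\varepsilon=\theta^{rn}.$$
Constants may depend on the fixed parameters. They never depend on $n$, on $\omega$, or on the words and functions considered.

Given $\omega$, let $\mathcal D$ be the family of functions $h=H(x',\cdot)-H(x'',\cdot)$, where $x',x''$ end with $\omega[-n,0]$. For $p\le-n$, the number $\Omega(\omega[p,0]w)$ is the maximum of $\operatorname{osc}_wh$ over those $h\in\mathcal D$ for which $x',x''$ end with $\omega[p,0]$. So estimates that are uniform on $\mathcal D$ give estimates for $\Omega$.

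In the coordinates $(\tilde s,u)$, with $\tilde s=s-\gamma_x(u)$, the graph $\Gamma^y$ has the form $u=u(x,y)+U(\tilde s)$. On this graph write
$$T_x(u)+T^y(s)=H(x,y)+V(\tilde s).$$
Then $U(0)=0$ and $V(0)=0$. Give weight $i$ to the Taylor coefficients of order $i$ of $U$ and $V$ at $0$. Let $\zeta(x,y)\in\mathbb R^{d_r}$ list all monomials of weight at most $r$ in these coefficients, including the monomial $1$. It is continuous in $(x,y)$.

For $F:B\to\mathbb R^{d_r}$, put
$$\operatorname{ev}_xF(y)=F(u(x,y))\cdot\zeta(x,y).$$
Let $\mathcal P$ be the space of polynomial maps $F$ of degree at most $r$, with a Euclidean norm $\|F\|$. We identify real constants with the elements of $\mathcal P$ that are multiples of the coordinate of the monomial $1$.

**Lemma 2.**

(a) *For $|e|=1$ there are maps $M_{x,e}:B\to GL_{d_r}(\mathbb R)$, uniformly bounded with their inverses in every $C^k$, such that*
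$$\zeta(x,ey)=M_{x,e}(u(xe,y))^{\top}\zeta(xe,y).$$

(b) *Let $x$ end with $\omega[-n,0]$. For each $h\in\mathcal D$ there is $F\in\mathcal P$ with $\|F\|\le C$ and $|h-\operatorname{ev}_xF|\le C\varepsilon$ on $[\omega[0,n]]$.*

*Proof.* (a) Mark the objects attached to $(xe,y)$ by primes. The map $f_e^{-1}$ has the form $\tilde s=P(\tilde s',u')$, $u=Q(\tilde s',u')$, where $P(0,\cdot)=0$ and $\partial_{\tilde s'}P(0,\cdot)$ is invertible. By (1), $V-V'$ is a constant plus the restriction of a smooth function of $(\tilde s',u')$ that does not depend on $y$.

Substitute $u'=u(xe,y)+U'(\tilde s')$. Since $P(0,\cdot)=0$, the coefficient of order $i$ of $\tilde s$, as a series in $\tilde s'$, is a polynomial of weight at most $i-1$ in the primed coefficients. By induction the same is true for the inverse series. The coefficients of order $i$ of $u$ and $V$, as series in $\tilde s'$, have weight at most $i$.

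Composing, the coefficients of order $i$ of $U,V$ are polynomials of weight at most $i$ in those of $U',V'$. These polynomials depend smoothly on $u(xe,y)$. They induce a linear map on monomials of weight at most $r$. The same calculation for $f_e$ gives its inverse.

(b) Let $x'$ end with $\omega[-n,0]$, and put $a=\gamma_{x'}-\gamma_x$ and $a'=T_{x'}-T_x$. Both are $O(\theta^n)$ in every $C^k$. With $u=u(x,y)$,
$$H(x',y)-H(x,y)=V(\tilde s)+a'(u+U(\tilde s)),\quad\text{where }\tilde s=a(u+U(\tilde s)).$$
Replace $(a,a')$ by $(ta,ta')$ and expand to order $r$ at $t=0$. The remainder at $t=1$ is $O(\varepsilon)$. By implicit differentiation, the coefficient of $t^i$ is a polynomial in the derivatives of $a,a'$ at $u$ and in the Taylor coefficients of $U,V$, of weight at most $i$.

Thus $H(x',\cdot)-H(x,\cdot)=\operatorname{ev}_xF+O(\varepsilon)$, with $F$ bounded in $C^{r+1}$. On $[\omega[0,n]]$ the point $u(x,y)$ varies by at most $2\theta^n$, so we may replace $F$ by a Taylor polynomial of degree $r$. Subtract the same formula for $x''$. ∎

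The next lemma is a version of Pliss's lemma that is uniform over a vector space.

**Lemma 3.** *Let $|\cdot|_0,\dots,|\cdot|_T$ be norms on an $N$-dimensional space, with $|F|_{t+1}\le e^{C}|F|_t$ and $|F|_0\le e^{CT}|F|_T$. For each $\delta>0$ there is $D=D(N,C,\delta)$ such that all but $\delta T$ of the times $t$ satisfy*
$$|F|_{t-j}\le e^{Dj}|F|_t\quad\text{for all }F\text{ and all }0\le j\le t.$$

*Proof.* It suffices to treat the norms $e^{-Ct}|\cdot|_t$. Their unit balls $B_t$ increase, and $\operatorname{vol}B_T\le e^{2CNT}\operatorname{vol}B_0$.

Suppose the inequality fails for $(t,j)$. Then some $F\in\partial B_{t-j}$ satisfies $e^{Dj}F\in B_t$. The sets $\frac12B_{t-j}+iF$, for integers $|i|\le e^{Dj}/2$, lie in $B_t$ and have disjoint interiors. For large $D$ this gives $\operatorname{vol}B_t\ge e^{Dj/2}\operatorname{vol}B_{t-j}$.

Working from the right, cover the bad times by disjoint intervals $(t-j,t]$ of this kind. Their total length is at most $4CNT/D$. ∎

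## 4. Upper bounds

This section applies to every smooth model.

**Lemma 4.** *There is $k\ge1$ with the following property. For every $\varrho>0$ there are a constant $C$ and, for each letter $a$, a seminormed space of functions on $[a]$ in which constants have seminorm zero, such that:*

(a) $\|H(x,\cdot)-H(x',\cdot)\|\le C$;

(b) $\operatorname{osc}_vh\le C\theta^{|v|}\|h\|$ *for every word $v$;*

(c) $\|h(w\,\cdot)\|\le\varrho\|h\|+C\operatorname{osc}h$ *whenever $|w|=k$.*

*Proof.* For a covector $\xi$, write $\xi'=(Df_w^\top)^{-1}\xi$. By hyperbolicity we can fix $k$ so that, for $|w|=k$ and $\xi\ne0$:

- if $|\xi_u|\le2|\xi_s|$, then $|\xi'_u|<|\xi'_s|$ and $|\xi'|\ge2|\xi|$;
- if $|\xi'_u|\ge|\xi'_s|$, then $|\xi'|\le|\xi|/2$.

Let $P$ be a Fourier multiplier with smooth symbol $0\le p\le1$. For $|\xi|\ge1$, take $p$ homogeneous of degree zero, equal to $1$ where $|\xi_u|\ge2|\xi_s|$, and equal to $0$ where $|\xi_u|\le|\xi_s|$. For an integer $m>d+1$, consider the Hilbert norm
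$$\|v\|_*^2=\|v\|_{H^{-m}}^2+\|Pv\|_{H^m}^2.$$

*Step 1: an essential norm estimate.* Let $Sv=\alpha\cdot v\circ f_w^{-1}$, with $\alpha\in C_c^\infty$. We claim that $S$ is bounded for $\|\cdot\|_*$, and that for every weakly null sequence
$$\limsup\|Sv_i\|_*\le C_*2^{-m}\limsup\|v_i\|_*,\tag{3}$$
with $C_*$ independent of $m$.

Split $v=Pv+(1-P)v$. The operator $S:H^m\to H^{-m}$ is compact. The operator $PS(1-P):H^{-m}\to H^m$ is smoothing by the first cone condition, and hence compact.

There remain $S(1-P)$ on $H^{-m}$ and $PS$ on $H^m$. After conjugation to $L^2$, each is the change of variables $f_w$ composed with a pseudodifferential operator of order zero. The principal symbols are
$$\alpha\,(1-p(\xi))\,(|\xi|/|\xi'|)^m\quad\text{and}\quad\alpha\,p(\xi')\,(|\xi'|/|\xi|)^m.$$
Both are bounded by $2^{-m}\|\alpha\|_\infty$. Modulo compact operators, the $L^2$ norm of such an operator is the supremum of its principal symbol. This proves (3).

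*Step 2: the spaces.* Let $\mathcal H$ be the completion, in the norm $\|\cdot\|_*$ applied to coefficients, of the space of pairs $\rho=(\rho_0,\rho_1)$ of smooth $d_s$-forms compactly supported in $Q=\{|s|,|u|<1/2\}$. Put
$$I\rho(y)=\int_{\Gamma^y}(\rho_0+T^y\rho_1).$$
A smooth compactly supported density on $\Gamma^y$ has bounded Fourier transform. By non-stationary phase, this transform decays rapidly on $\operatorname{supp}(1-p)$. So $\rho\mapsto I\rho(y)$ and $\rho\mapsto\int_{\Gamma^y}\rho_1$ are bounded on $\mathcal H$. Differentiating along the segment between two pairs $(\gamma^y,T^y)$ costs one power of $|\xi|$. Hence
$$\operatorname{osc}_vI\rho\le C\theta^{|v|}\|\rho\|_*.$$

Let $\mathcal H_a$ be the closed subspace on which $\int_{\Gamma^y}\rho_1=0$ for all $y\in[a]$. Define
$$\|h\|=\inf\{\|\rho\|_*:\rho\in\mathcal H_a,\ I\rho-h\text{ is constant on }[a]\}.$$
Then (b) holds.

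*Step 3: proof of (a).* Let $\chi\in C_c^\infty(Q)$ equal $1$ on $\{|s|,|u|\le1/4\}$. Put
$$\rho_1^x=\chi\,\delta(s-\gamma_x(u))\bigwedge_id(s_i-\gamma_{x,i}(u)),\qquad\rho_0^x=T_x\rho_1^x.$$
The coefficients have bounded Fourier transforms that decay rapidly on $\operatorname{supp}p$. So $\rho^x$ is bounded in $\mathcal H$. Mollifying in $s$ gives $\int_{\Gamma^y}\rho^x_1=1$ and $I\rho^x=H(x,\cdot)$. Thus $\rho^x-\rho^{x'}\in\mathcal H_a$, and (a) follows.

*Step 4: proof of (c).* Enlarging $k$ at the outset, we may assume $f_w(Q)\subset\{|s|<1/4\}$. Set
$$\mathcal T\rho=\pm\chi\,(f_w)_*(\rho_0+t_w\rho_1,\ \rho_1),$$
with the sign determined by the orientation of the stable graphs. By (1), $\mathcal T$ maps $\mathcal H_{w_0}$ to $\mathcal H_{w_k}$, and $I\mathcal T\rho(y)=I\rho(wy)$. The constant in (1) contributes nothing, because $\rho_1$ has integral zero. As $\mathcal T$ is a matrix of operators of the form $S$, it satisfies (3). Choose $m$ with $C_*2^{-m}<\varrho$.

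If (c) failed for every $C$, there would be $h_i$ with $\|h_i\|=1$, $\operatorname{osc}h_i\to0$ and $\|h_i(w\,\cdot)\|>\varrho$. Their representatives $\rho_i$ of minimal norm are orthogonal to $\{\rho\in\mathcal H_{w_0}:I\rho\text{ is constant}\}$. Every weak limit of the $\rho_i$ also belongs to that subspace. So $\rho_i\to0$ weakly, which contradicts (3). ∎

**Proposition 5.** *For every $\delta>0$ there is $K$ such that, for all large $n$ and every $\omega$, all but $\delta n$ of the times $q\in[2n,Ln]$ are* tame*, meaning that*
$$\operatorname{osc}_{\omega[0,q]v}h\le K\theta^{|v|}\big(\operatorname{osc}_{\omega[0,q]}h+\varepsilon\big)\quad\text{for all }h\in\mathcal D\text{ and all }v.$$

*Proof.* Take $x$ ending with $\omega[-n,0]$. Apply Lemma 3 on $\mathcal P$ to the norms
$$|F|_t=\operatorname{osc}_{\omega[0,t]}\operatorname{ev}_xF+\varepsilon\|F\|,\qquad0\le t\le Ln.$$
Put $h_t=h(\omega[0,t]\,\cdot)$. By Lemma 2(b), for all but $\delta n$ values of $q$,
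$$\operatorname{osc}h_{q-j}\le Ce^{Dj}(\operatorname{osc}h_q+\varepsilon)\qquad(0\le j\le n,\ h\in\mathcal D).$$
Take $\varrho<\min(e^{-Dk},\theta^{rk})$ in Lemma 4. Part (a) gives $\|h_t\|\le C$ for all $t$. Iterating part (c) $\lfloor n/k\rfloor$ times gives
$$\|h_q\|\le C\varrho^{\lfloor n/k\rfloor}+C\sum_{i\ge1}\varrho^{i-1}e^{Dki}(\operatorname{osc}h_q+\varepsilon)\le C'(\operatorname{osc}h_q+\varepsilon).$$
Now apply part (b). ∎

Reversing time gives the same statement for extensions of words to the left.

## 5. Lower bounds

From now on the model is nondegenerate. The map $F\mapsto\operatorname{ev}_xF$ may have a large kernel, which we first factor out.

### 5.1. Two spaces of sections

For a transition $e$, put $F_e=M_{x,e}\cdot F\circ g_{x,e}$. Iterating defines $F_w=M_{x,w}\cdot F\circ g_{x,w}$, and Lemma 2(a) gives
$$\operatorname{ev}_xF(wy)=\operatorname{ev}_{xw}F_w(y).$$

A smooth field $\mathcal V$ of $m$-planes in $\mathbb R^{d_r}$ over $B$ *carries* the past $x$ if $\zeta(x,y)\in\mathcal V(u(x,y))$ for all $y$. In that case $M_{x,w}^{-\top}\mathcal V\circ g_{x,w}$ carries $xw$. Choose a past $x_*$ and a field carrying it, with $m$ minimal over all pasts. Since $\zeta\ne0$, we have $m\ge1$.

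Minimality also excludes a field of $(m-1)$-planes that has the carrying property only near one point $u(x,y)$. Indeed, transport along a long prefix of $y$ would define such a field on all of $B$.

Let $x$ consist of $x_*$, then a connecting word of bounded length, then $\omega[-n,0]$. Represent the field carrying $x_*$ by a nowhere vanishing decomposable $m$-vector. Transport it by the matrices $\bigwedge^mM^{-\top}$. This gives $m$-vector fields $\eta$ for $x$ and $\eta_w$ for $xw$. For $F\in\mathcal P$, define
$$\Theta F=(\iota_F\eta,\ \varepsilon F\otimes\eta),\qquad(\Theta F)_w=(\iota_{F_w}\eta_w,\ \varepsilon F\otimes\eta_w).$$
Here $\iota$ is contraction. In the second component, $F$ is regarded as a constant vector of $\mathcal P$.

We work with the two spaces $\mathbb R\eta$ and $\Theta(\mathcal P)$. Let $G$ belong to either of them. Write $\|G\|_k$ for the $C^k(B)$ norm and $J^kG$ for the $k$-jet. Write $JG=J^{N-1}G$, where $N$ is the dimension of the space containing $G$. In particular $J\eta=\eta$.

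In both spaces, one step of $G\mapsto G_w$ is composition with a contraction followed by multiplication by a uniformly smooth invertible matrix. With $g=g_{xw,v}$, the chain rule gives
$$e^{-C_0|v|}|G_w(gu)|\le|G_{wv}(u)|\le e^{C_0|v|}|G_w(gu)|,\tag{4}$$
$$\|G_{wv}\|_k\le C_ke^{C_0|v|}\big(\theta^{k|v|}\|G_w\|_k+\|G_w\|_{k-1}\big),\tag{5}$$
$$|J^kG_w(gu)|\le e^{C_k|v|}|J^kG_{wv}(u)|.\tag{6}$$
The exponent $C_0$ does not depend on $k$.

Apply these bounds between $x_*$ and $x$, and use $|\Theta F|\ge\varepsilon\|F\||\eta|$. We obtain a constant $C'$, independent of $k$, such that
$$\|G\|_k\le C_ke^{C'n}\min_B|G|.\tag{7}$$

Call $w$ *$D$-doubling* if $n\le|w|\le Ln$ and
$$\|G_{w'}\|_0\le e^{D(|w|-|w'|)}\|G_w\|_0$$
for every prefix $w'$ of $w$ and every $G$ in either space. By (4), (7) and Lemma 3:

**(D)** For each $\delta>0$ there is $D$ such that, in any word of length $Ln$, all but $\delta n$ of the prefixes of length at least $n$ are $D$-doubling.

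Call $w$ *regular*, with constants $(K_k)_{k\ge0}$, if for all such $G$
$$\|G_w\|_k\le K_k\|G_w\|_0\quad(k\ge1),\qquad\|G_w\|_0\le K_0\min_B|JG_w|.$$

### 5.2. Regular words are frequent

**Lemma 6.** *Let $w$ be $D$-doubling and let $\|G_w\|_0=1$. Then $\|G_w\|_k\le C_k$ for all $k$, and $\min_B|J^{k_0}G_w|\ge c$. The constants $C_k,k_0,c$ may depend on $D$.*

*Proof.* Let $t=|w|$, and write $G_i$ for the transport of $G$ along the prefix of length $i$. Put $D'=D+C'$ and
$$m_k=\max_{0\le j\le t}e^{-D'j}\|G_{t-j}\|_k.$$
Then $m_0=1$, and (7) gives $\|G_0\|_k\le C_ke^{D't}$.

Take any $k$ with $e^{C_0+D'}\theta^k<1$. Then take $i$ with $C_k(e^{C_0+D'}\theta^k)^i\le1/2$. Use (5) with $|v|=i$ when $t-j\ge i$, and the bound on $G_0$ otherwise. This gives
$$m_k\le\tfrac12m_k+Cm_{k-1}+C.$$
By interpolation, $m_{k-1}\le\kappa m_k+C_\kappa m_0$ for every $\kappa>0$. So $m_k$ is bounded.

Fix such a $k$, and let $u\in B$. Apply Taylor's formula to $G_{t-j}$ on the image of $B$ under the last $j$ contractions. With (4) and (6), this gives
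$$1=\|G_t\|_0\le C_{k,j}|J^{k-1}G_t(u)|+C(e^{C_0+D'}\theta^k)^j.$$
Choose a fixed $j$ for which the last term is at most $1/2$. ∎

**Lemma 7.** *Given $D$ and $l$, there is $l'$ with the following property. If $w$ is $D$-doubling, every continuation $v$ of length $l$ extends to a continuation $v'$ of length $l'$ such that $wv'$ is regular and $\|G_{wv'}\|_0\asymp\|G_w\|_0$ for all $G$. Every further extension by at most $l''$ letters is also regular. The constants depend only on $D,l,l''$ and the fixed parameters.*

*Proof.* The $N$-dimensional spaces of smooth maps that satisfy the bounds of Lemma 6 form a compact family in the $C^\infty$ topology. Let $\mathcal G$ be one of them and let $\bar x$ be a past. We claim that $G\mapsto J^{N-1}G(u(\bar x,y))$ is injective on $\mathcal G$ for some $y\in[v]$.

We use the classical Wronskian argument. At any point $u(\bar x,y)$ with $y\in[v]$, the Taylor series of a basis $G^1,\dots,G^N$ are linearly independent over $\mathbb R$, by the lower bound in Lemma 6. Let $\mathbb K$ be the fraction field of the ring of formal power series at that point. Let $W_i\subset\mathbb K^N$ be spanned by the rows $(\partial^\alpha G^1_c,\dots,\partial^\alpha G^N_c)$, where $|\alpha|\le i$ and $c$ runs over the components.

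Suppose $W_{N-1}\ne\mathbb K^N$. Since $W_0\ne0$, we have $W_i=W_{i+1}\ne\mathbb K^N$ for some $i$. This subspace is stable under differentiation, so its reduced echelon basis has constant entries. It is therefore annihilated by a nonzero real vector, contradicting linear independence.

Hence some $N\times N$ minor of the matrix of $(N-1)$-jets has a nonzero Taylor series. By nondegeneracy it is nonzero at some $u(\bar x,y)$ with $y\in[v]$. This proves the claim.

Injectivity persists, with a uniform lower bound, for nearby pasts, spaces and points. Use compactness, first for $\mathbb R\eta$ and then for $\Theta(\mathcal P)$. We obtain an extension $v'$ of a fixed length $l'$ such that
$$|JG_w|\ge c\|G_w\|_0\quad\text{on }g_{xw,v'}(B)$$
for all $G$ in both spaces. All the assertions now follow from (4)–(6) and Lemma 6. ∎

**Proposition 8.** *For every $\delta>0$ there are regularity constants and $c>0$ such that, outside a set of $\mu$-measure $e^{-cn}$, the word $\omega[0,q]$ is regular for all but $\delta n$ of the times $q\in[n,Ln]$.*

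*Proof.* Condition on $\omega[-n,0]$. Choose $D$ by (D), with $\delta/8$ in place of $\delta$. Whether $\omega[0,q]$ is doubling depends only on the letters revealed by time $q$.

Divide $[n,Ln]$ into blocks of a large fixed length $\ell$. Call a block *rich* if at least half of its times are doubling. The other blocks have total length at most $\delta n/4$. A *success* is a doubling time followed, within its block, by the continuation given by Lemma 7 with $l=0$.

By (G), conditionally on all earlier letters, the probability that a block is rich and contains no success tends to zero as $\ell\to\infty$. Fix $\ell$ large. By Azuma's inequality, such blocks have total length at most $\delta n/4$, except with probability $e^{-cn}$. If a block contains a success, every time in the next block is regular, by Lemma 7 with $l''=2\ell$. ∎

### 5.3. Comparison between regular words

Define a norm on $\mathcal P$ by $\mathsf N_w(F)=\|(\Theta F)_w\|_0/\|\eta_w\|_0$.

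**Lemma 9.** *If $w$ is regular, then*
$$\mathsf N_w(F)\asymp\sup_{[w]}|\operatorname{ev}_xF|+\varepsilon\|F\|,$$
*with constants depending on the regularity constants.*

*Proof.* Let $\hat F(u)$ be the orthogonal projection of $F_w(u)$ onto the plane of $\eta_w(u)$. Then $\operatorname{ev}_{xw}\hat F=\operatorname{ev}_{xw}F_w$. For every vector $a$,
$$\langle\hat F,a\rangle\,|\eta_w|^2=\langle\iota_{F_w}\eta_w,\iota_a\eta_w\rangle.\tag{8}$$
In particular $|\iota_{F_w}\eta_w|=|\hat F||\eta_w|$. Regularity gives $|\eta_w|\ge\|\eta_w\|_0/K_0$. So the right side in the lemma is at most $C\mathsf N_w(F)$.

Suppose the reverse inequality fails. Then there is a sequence of data, all with the same regularity constants, for which $\mathsf N_w(F)=1$ and the right side tends to zero. By regularity and (8), the maps $\eta_w/\|\eta_w\|_0$ and $\hat F$ are bounded in every $C^k$. Pass to a subsequence along which they converge to $\eta_\infty$ and $F_\infty$, and $xw$ converges to a past $x_\infty$.

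The limit $\eta_\infty$ is nowhere zero and defines an $m$-plane field $\mathcal V$ carrying $x_\infty$. The map $F_\infty$ is a section of $\mathcal V$ with $\operatorname{ev}_{x_\infty}F_\infty=0$.

Since $\varepsilon\|F\|\to0$, the maps $(\Theta F)_w/\|\eta_w\|_0$ converge to $(\iota_{F_\infty}\eta_\infty,0)$. By regularity, the jet $J$ of this limit is nowhere zero. So $F_\infty$ does not vanish to infinite order anywhere. By nondegeneracy, $F_\infty\neq0$ at some point of $Y_{x_\infty}$. Near that point, $\mathcal V\cap F_\infty^\perp$ is a field of $(m-1)$-planes with the carrying property. This contradicts the minimality of $m$. ∎

**Proposition 10.** *There is $A>0$, depending only on the model and on $r$, with the following property. If $w$ begins with $\omega[0,n]$ and both $w$ and $wv$ are regular, then*
$$\operatorname{osc}_wh\le Ke^{A|v|}(\operatorname{osc}_{wv}h+\varepsilon)\qquad(h\in\mathcal D).$$
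*Only $K$ depends on the regularity constants.*

*Proof.* Apply (6), with $k=\dim\mathcal P-1$, to $\Theta F$, and apply (4) to $\eta$. By the regularity of both words,
$$\mathsf N_w(F)\le Ke^{A|v|}\mathsf N_{wv}(F)\qquad(F\in\mathcal P).$$
Take the approximation of $h$ given by Lemma 2(b), and subtract from it a value of $h$ on $[wv]$. Then apply Lemma 9 to both sides. ∎

## 6. Words at every scale

Assume now that the model is also non-flat.

**Proposition 11.** *There is $A_1$ such that $\Omega(W)\ge e^{-A_1(|W|+1)}$ for every word $W$.*

*Proof.* Take $L=7$ and choose $r$ with $\theta^r\le e^{-6A_0}$. By non-flatness there are $\omega$ and $h\in\mathcal D$ with $\operatorname{osc}_{\omega[0,3n]}h\ge e^{-4A_0n}$. By Proposition 5 and (D), there is a tame time $q\in[2n,3n]$ such that $w=\omega[0,q]$ is doubling.

By tameness there are continuations $v_1,v_2$ of bounded length such that the values of $h$ on $[wv_1]$ and on $[wv_2]$ differ by at least $\frac12e^{-4A_0n}$. Extend $wv_1$ and $wv_2$ to regular words $w_1,w_2$ by Lemma 7. That lemma also gives $\mathsf N_{w_1}\asymp\mathsf N_w\asymp\mathsf N_{w_2}$. Apply Lemma 9 to the approximation of $h$ minus a value of $h$ on $[w_1]$. We obtain
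$$\operatorname{osc}_{w_1}h\ge ce^{-4A_0n}.$$

Put $\kappa=\min(1,A_0/(4A))$, and let $W$ be any word with $|W|\le\kappa n$. Continue $w_1$ by a connecting word of bounded length, then by $W$, then arbitrarily. Apply (D) with $\delta=\kappa/2$, and then Lemma 7. This gives a regular word $w_1v$ such that $v$ contains $W$ and $|v|\le3\kappa n$.

The regularity constants of $w_1v$ depend on $\kappa$, but $A$ does not. So Proposition 10 gives, for large $n$,
$$\Omega(W)\ge\operatorname{osc}_{w_1v}h\ge ce^{-4A_0n-3A\kappa n}-\varepsilon\ge e^{-5A_0n}.$$
This holds for all large $n$ and all $W$ with $|W|\le\kappa n$, which proves the proposition. ∎

Put $\vartheta=\sqrt\theta$ and
$$\Omega^*(w)=\sup_{v,v'}\vartheta^{-|v|-|v'|}\Omega(vwv').$$
Then
$$\Omega(w)\le\Omega^*(w)\le C\theta^{|w|},\qquad\Omega^*(vwv')\le\vartheta^{|v|+|v'|}\Omega^*(w).\tag{9}$$
Call $w$ *$(K,\beta)$-good* if $\beta/K\le\Omega(w)\le\Omega^*(w)\le\beta$.

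**Proposition 12.** *There are $K,L,c$ such that the following holds for all small $\beta$, with $n=\lfloor\log(1/\beta)/(7A_1)\rfloor$. Outside a set of $\mu$-measure $e^{-cn}$, there are at least $n/4$ intervals $[p,q]\subset[-3n,Ln]$ for which $\omega[p,q]$ is $(K,\beta)$-good.*

*Proof.* Write $\Omega(p,q)$ and $\Omega^*(p,q)$ for the values on $\omega[p,q]$. We consider $p\in[-3n,-2n]$.

By Proposition 11, $\Omega^*(p,q)>\beta$ for $q\le3n$. By (9), we can choose $L$ so that $\Omega^*(p,q)\le\beta$ for $q\ge(L-1)n$. Next, by Proposition 11, choose $r$ so that $\varepsilon\le\Omega(p,q)$ for all $q\le Ln$. This fixes $A$. Finally put
$$A'=A/\log(1/\vartheta),\qquad\delta=1/(8(A'+1)).$$

Let $\mathsf P$ be the set of $p\in[-3n,-2n]$ that are tame for extensions to the left. Let $\mathsf Q$ be the set of $q\in[2n,Ln]$ that are tame and for which $\omega[0,q]$ is regular. By Propositions 5 and 8, we may assume that $|\mathsf P|\ge n/2$ and that $\mathsf Q$ omits at most $\delta n$ times.

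Since $\Omega(vwv')\le\sqrt{\Omega(vw)\Omega(wv')}$, tameness on both sides gives
$$\Omega^*(p,q)\le C\,\Omega(p,q)\qquad(p\in\mathsf P,\ q\in\mathsf Q).\tag{10}$$

Assign to each $p\in\mathsf P$ the consecutive elements $q^-<q^+$ of $\mathsf Q$ with
$$\Omega^*(p,q^+)\le\beta<\Omega^*(p,q^-).$$
Let $\ell=q^+-q^-$ be the length of this gap. By (10) and Proposition 10,
$$C^{-1}e^{-A\ell}\beta\le\Omega(p,q^+)\le\Omega^*(p,q^+)\le\beta.\tag{11}$$
By (9), decreasing $p$ by one multiplies $\Omega^*(p,q^+)$ by at most $\vartheta$. So at most $A'\ell+C''$ values of $p$ are assigned to a given gap, for some constant $C''$.

Put $\ell_0=\max(2,C'')$. The gaps of length at least $\ell_0$ have total length at most $2\delta n$. They therefore receive at most $2(A'+1)\delta n=n/4$ values of $p$. For each remaining $p\in\mathsf P$, (11) shows that $\omega[p,q^+]$ is good with $K=Ce^{A\ell_0}$. ∎

## 7. Proof of Theorem 1

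Let $|b|$ be large. Put
$$R=\frac8{1-\vartheta},\qquad\delta_0=\frac1{10R},\qquad\beta=\frac{\delta_0}{2|b|}.$$
Take $K,L,n$ from Proposition 12, so that $n\asymp\log|b|$. From now on, "good" means $(K,\beta)$-good.

For distinct futures with $y_0=y'_0$ and $w=y\wedge y'$, define
$$d_b(y,y')=|b|\Omega^*(w)+C_\psi\theta^{|w|},\qquad C_\psi=1+\operatorname{Lip}\psi.$$
Set $d_b=\infty$ if $y_0\ne y_0'$. This is an ultrametric, and by (9) each inverse branch of $\sigma$ contracts it by $\vartheta$. By (2), the values of $\psi+ib\tau$ at $ey$ and $ey'$ differ by at most $d_b(y,y')$. Good words are long by Proposition 11, so their cylinders have $d_b$-diameter at most $\delta_0$.

Let $[h]_b$ be the $d_b$-Lipschitz constant of $h$ over pairs with $d_b\le\delta_0$. Put $\|h\|_b=\max(\|h\|_\infty,[h]_b/R)$. Then
$$[\mathcal L_{ib}h]_b\le\vartheta[h]_b+2\|h\|_\infty,\qquad\|\mathcal L_{ib}\|_b\le1,\qquad\|h\|_b\le\|h\|_{\rm Lip}\le C|b|\,\|h\|_b.\tag{12}$$
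Fix $h$ with $\|h\|_b\le1$, and put $h_j=\mathcal L_{ib}^jh$.

**Step 1: majorants.** We will choose a large integer $m$, then a small $\kappa>0$, then a small $\rho\le\min(\delta_0,\kappa/m)$. None of them depends on $b$. Define $W_0=1$ and
$$Z_j=\{|h_j|^2\le(1-\kappa)\mathcal L_0W_{j-1}\},\qquad\chi_j=e^{-(\rho-d_b(\cdot,Z_j))_+},\qquad W_j=\chi_j\,\mathcal L_0W_{j-1}.$$
We claim that, whenever $d=d_b(y,y')\le\delta_0$,
$$|h_j|^2\le W_j,\qquad W_j(y')\le e^{Rd}W_j(y),\qquad|h_j(y)-h_j(y')|\le Rd\sqrt{W_j(y)}.\tag{13}$$

This holds for $j=0$. Assume it for $j-1$. Compare the branches term by term and use Cauchy–Schwarz. This shows that the pair $(h_j,\mathcal L_0W_{j-1})$ satisfies (13) with $R$ replaced by $R\vartheta+2=R-6$.

The function $\log\chi_j$ is $1$-Lipschitz and $\chi_j\ge e^{-\rho}$. So the last two inequalities hold for $W_j$ when $\rho$ is small. The first needs checking only at points $y'$ within distance $\rho$ of $Z_j$. There,
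$$|h_j(y')|\le(\sqrt{1-\kappa}+R\rho)\,e^{R\rho/2}\sqrt{\mathcal L_0W_{j-1}(y')}\le\sqrt{W_j(y')}$$
if $\rho$ is small in terms of $\kappa$. This proves (13).

**Step 2: if $j\ge m$ and $w$ is good, then $[w]$ meets $Z_j$.** Suppose not. For $y\in[w]$ and $|v|=m$, put
$$p_v=e^{\psi_m(vy)},\qquad z_v=e^{ib\tau_m(vy)}h_{j-m}(vy).$$
Then $\sum p_v=1$ and $\sum p_vz_v=h_j(y)$. Since $y\notin Z_j$ and $m\rho\le\kappa$,
$$|h_j(y)|^2\ge(1-2\kappa)\mathcal L_0^mW_{j-m}(y).$$
For $\kappa\le1/4$, it follows that
$$\sum_vp_v\Big(|z_v-h_j(y)|^2+\big(W_{j-m}(vy)-|z_v|^2\big)\Big)\le4\kappa|h_j(y)|^2.$$
All terms are nonnegative, and $p_v\ge e^{-Cm}$. So the ratios $z_v/h_j(y)$ and $W_{j-m}(vy)/|z_v|^2$ are both $1+O(e^{Cm}\sqrt\kappa)$.

For small $\kappa$, (13) then gives $h_{j-m}(vy')/h_{j-m}(vy)=1+O(\vartheta^m)$ for all $y,y'\in[w]$. Compare two branches $v,v'$ at $y$ and at $y'$, and use (2). We get
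$$e^{ib\Delta(x^{v_0}v,\,x^{v'_0}v';\,y,y')}=1+O(\vartheta^m+e^{Cm}\sqrt\kappa).$$

Choose $x,x',y,y'$ attaining $\Omega(w)$, and let $v,v'$ be the final words of length $m$ of $x,x'$. The value of $\Delta$ above differs from $\pm\Omega(w)$ by at most $\Omega(vw)+\Omega(v'w)\le2\vartheta^m\beta$. Hence
$$e^{ib\Omega(w)}=1+O(\vartheta^m+e^{Cm}\sqrt\kappa).$$
But $\delta_0/(2K)\le|b|\Omega(w)\le\delta_0/2$. This is a contradiction if $m$ is large and $\kappa$ is then small.

**Step 3: decay in $L^2$.** Put $J=(L+4)n$. Since $\mathcal L_0$ is dual to composition with $\sigma$,
$$\int|h_J|^2d\mu\le\int W_J\,d\mu=\int\prod_{j=1}^J\chi_j\circ\sigma^j\,d\mu.\tag{14}$$
By Proposition 12 and shift invariance, with probability at least $1-e^{-cn}$ there are at least $n/4$ good words $\omega[j,q]$ with $m\le j\le q\le J$. By (9), only boundedly many of them share a left endpoint, and only boundedly many share a right endpoint.

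Reveal $\omega$ from left to right. Suppose that a good word $\omega[j,q]$ has just been completed. By Step 2 there is a continuation of a fixed length $l$ that forces $d_b(\sigma^j\omega,Z_j)\le\rho/2$. It therefore forces $\chi_j(\sigma^j\omega)\le e^{-\rho/2}$.

Prescribe such a continuation at each opportunity, keeping the prescriptions at least $l$ apart. By (G), outside a set of exponentially small measure, at least $c'n$ distinct factors in (14) are at most $e^{-\rho/2}$. All the other factors are at most $1$. Thus $\int|h_J|^2d\mu\le|b|^{-c}$ for some $c>0$.

**Step 4: conclusion.** The spectral gap of $\mathcal L_0$, together with (12), gives
$$|h_{J+i}|^2\le\mathcal L_0^i|h_J|^2\le|b|^{-c}+C|b|e^{-ci}.$$
Take $i$ to be a large multiple of $\log|b|$, and then iterate the first inequality of (12). After decreasing $c$, we obtain $\|\mathcal L_{ib}^{J'}\|_b\le|b|^{-c}$ for some $J'\asymp\log|b|$. Submultiplicativity and (12) now give
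$$\|\mathcal L_{ib}^j\|_{\rm Lip}\le C|b|^2e^{-cj}\qquad(j\ge0).$$

On the disc $|z-ib|\le1$ we have the elementary bound $\|\mathcal L_z^j\|_{\rm Lip}\le C|b|e^{Cj}$. The function $z\mapsto\log\|\mathcal L_z^j\|_{\rm Lip}$ is subharmonic. Apply the two-constants theorem on each half of the disc. This extends the estimate to small $|\operatorname{Re}z|$, with $c/2$ in place of $c$. ∎

## 8. Proofs of the main results

**Lemma 13.** *The model of a hyperbolic attractor is nondegenerate. It is non-flat if the attractor is not jointly integrable.*

*Proof.* An attractor contains its unstable manifolds, and Markov rectangles are proper. So every piece $\{u(x,y):y\in[v]\}$ has nonempty interior. Thus $Y_x$ is the closure of its interior, which gives nondegeneracy.

For non-flatness we use connectedness of unstable leaves, as in [Do]. Cover $\Lambda$ by finitely many flow boxes whose local orbit spaces are products $S\times U$, where $U$ is an unstable ball. In each box, the temporal distance $\delta(s,s';u,u')$ is continuous, and additive in each pair of variables. We take the Markov rectangles much smaller than the boxes. They then project to finitely many closed products $S_a\times U_a$, lying in a slightly larger box and covering $S\times U$.

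Disjoint sets $S_a$ are a positive distance apart. By assumption there are arbitrarily small quadrilaterals with $\delta(s,s';u,u')\ne0$. Choose one so small that $s\in S_a$ and $s'\in S_{a'}$ imply $S_a\cap S_{a'}\ne\emptyset$. Since $U$ is connected, the range of $\delta(s,s';u,\cdot)$ contains a nontrivial interval.

The ball $U$ is covered by the sets $U_a\cap U_{a'}$ with $s\in S_a$ and $s'\in S_{a'}$. On such a set, choose $s''\in S_a\cap S_{a'}$ and write
$$\delta(s,s';u,\cdot)=\delta(s,s'';u,\cdot)+\delta(s'',s';u,\cdot).$$
The increments of each summand are values of $\pm\Delta$. Let $N$ be the number of letters, and put $\Omega_n=\max_{|w|=n}\Omega(w)$. The range of each summand is covered by $N^n$ intervals of length $\Omega_n$. Therefore $N^{2n}\Omega_n\ge c>0$. ∎

### Proof of Theorem A

*(1) implies (2) and the orbit count.* By Lemma 13, Theorem 1 applies to every normalized Hölder potential. Replacing $\tau$ by a cohomologous positive one-sided roof conjugates $\mathcal L_z$ by a multiplication operator. This costs only a power of $|z|$.

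Moreover, $\mathcal L_{ib}$ has spectral radius less than one for every real $b\ne0$. Otherwise $e^{ib\tau}$ would be multiplicatively cohomologous to a constant [PP, Chapter 4]. The same would then hold for all multiples of $b$, contradicting Theorem 1.

We now use two standard consequences of these spectral bounds, the same ones used in [TZ, §3] and [St].

- If they hold for $\psi$, the suspension of the Gibbs measure of $\psi$ is exponentially mixing for Hölder observables [Po, Do].
- If they hold for the normalization of $-h\tau$, the prime orbit theorem holds with an exponentially small relative error [PS].

Every Hölder equilibrium state on $\Lambda$ is the image of such a suspension under the Hölder coding map [BR]. This proves (2) and the orbit count.

*(2) implies (3)* trivially.

*(3) implies (1).* Suppose $\Lambda$ is jointly integrable. Near any point of $\Lambda$, measure flow time from the union of the local strong stable leaves through one local strong unstable leaf. This gives a Hölder function $h_i$ that is constant on local strong leaves of both kinds and satisfies $h_i\circ\phi^t=h_i+t$ locally. By the local product structure, the differences $h_i-h_j$ are locally constant.

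Choose finitely many compact domains for the $h_i$, with interiors covering $\Lambda$, and a subordinate Lipschitz partition of unity $\chi_i$. The differences $h_i-h_j$ take finitely many values $c_1,\dots,c_N$. By Dirichlet's theorem there are arbitrarily large $b$ with $e^{ibc_k}=1+O(b^{-1/N})$ for all $k$. The function $F=\sum\chi_ie^{ibh_i}$ then has Hölder norm $O(b)$ and satisfies
$$|F|=1+O(b^{-1/N}),\qquad F\circ\phi^t=e^{ibt}F+O\big((1+t)b^{-1/N}\big).$$

Taking $t=\pi/b$ shows that $\int F\,d\mu\to0$ for any invariant probability measure $\mu$. At time $t=b^{1/(2N)}$, the correlation of $F$ with $\bar F$ therefore has modulus tending to $1$. Exponential mixing would bound it by $Cb^2\exp(-cb^{1/(2N)})$, a contradiction. ∎

### Proof of Corollary B

By Theorem A, we need only consider a mixing flow on a manifold $M$ that is jointly integrable. Plante [Pl, Theorems 3.1 and 3.7] proved that a jointly integrable Anosov flow has a global section, and that in codimension one it is a constant-time suspension. Such a suspension is not mixing, which settles the case of codimension one.

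In general, take a connected section $N$ with return map $f$. If $f$ fixes no nonzero class in $H^1(N;\mathbb R)$, the Wang sequence gives $b_1(M)=1$. The local functions $h_i$ above define a nonzero class in $H^1(M;\mathbb R)$, whose periods then form a cyclic group $c\mathbb Z$. After adding constants to the $h_i$, the functions $e^{2\pi ih_i/c}$ glue to a nonconstant continuous eigenfunction of the flow. This contradicts mixing. ∎

### Proof of Corollary C

Let $f$ be the diffeomorphism. Passing to a power of $f$ on each mixing component, we may assume that $\Lambda$ is mixing.

In [L1], bunching is used only to obtain Theorem 6.3 of that paper (see the beginning of its §4, and its §6). That theorem is the bound
$$\|\mathcal L_{ib}^jh\|_\infty\le C|b|^Ce^{-cj}\|h\|_{C^\alpha}\qquad(|b|\ge C),$$
where the twist is a one-sided function Hölder cohomologous to $\log\|Df|_{E^u}\|$. So it suffices to prove this bound.

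Lift $f$ to the projectivized tangent bundle. Since $\dim E^u=1$, the lift contracts the fibres near $\hat\Lambda=\{(z,E^u_z):z\in\Lambda\}$. Hence $\hat\Lambda$ is a hyperbolic attractor conjugate to $\Lambda$. The function
$$t(z,[v])=\log\frac{\|Df_zv\|}{\|v\|}$$
is $C^\infty$, and for a smooth adapted metric it is positive near $\hat\Lambda$. A fine Markov partition of $\Lambda$ therefore gives a smooth model of the suspension of $\hat\Lambda$ under $t$.

If this suspension were jointly integrable, we would have $\Delta\equiv0$ for a sufficiently fine partition. By (2), $\tau$ would depend on only two letters. The periodic Lyapunov exponents would then span a finite-dimensional $\mathbb Q$-vector space, contrary to assumption. So Lemma 13 and Theorem 1 apply. Changing the twist by a Hölder coboundary costs a power of $|b|$, and the required bound follows. ∎

## References

[ABV] V. Araújo, O. Butterley, P. Varandas, *Open sets of Axiom A flows with exponentially mixing attractors*, Proc. Amer. Math. Soc. 144 (2016).

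[Ar] V. Araújo, *Mixing implies exponential mixing among codimension one hyperbolic attractors and Anosov flows*, arXiv:2209.04907.

[Bo] R. Bowen, *Symbolic dynamics for hyperbolic flows*, Amer. J. Math. 95 (1973).

[BR] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).

[BT] V. Baladi, M. Tsujii, *Anisotropic Hölder and Sobolev spaces for hyperbolic diffeomorphisms*, Ann. Inst. Fourier 57 (2007).

[BW] O. Butterley, K. War, *Open sets of exponentially mixing Anosov flows*, J. Eur. Math. Soc. 22 (2020).

[DJ] S. Dyatlov, L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, Anal. PDE 11 (2018).

[DL] M. Demers, C. Liverani, *Recent progress in the application of transfer operators to dispersing billiards*, arXiv:2606.10155.

[Do] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).

[FRS] F. Faure, N. Roy, J. Sjöstrand, *Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances*, Open Math. J. 1 (2008).

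[L1] G. Leclerc, *Fourier decay of equilibrium states for bunched attractors*, arXiv preprint, January 2023.

[L2] G. Leclerc, *Fourier decay of equilibrium states and the Fibonacci Hamiltonian*, arXiv:2507.23731.

[Li] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).

[Pl] J. Plante, *Anosov flows*, Amer. J. Math. 94 (1972).

[Po] M. Pollicott, *On the rate of mixing of Axiom A flows*, Invent. Math. 81 (1985).

[PP] W. Parry, M. Pollicott, *Zeta functions and the periodic orbit structure of hyperbolic dynamics*, Astérisque 187–188 (1990).

[PS] M. Pollicott, R. Sharp, *Exponential error terms for growth functions on negatively curved surfaces*, Amer. J. Math. 120 (1998).

[St] L. Stoyanov, *Gibbs measures for contact Anosov flows are all exponentially mixing*, arXiv:2501.02537; see also arXiv:1712.03103.

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).
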